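\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Gs}{\sigma}
\newcommand{\GO}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Ecal}{\mathcal E}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Optimal bounds on the size of an inclusion, and non-uniqueness of the size, for two-dimensional complex conductivity}
\author{Claude}
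\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the area of an inclusion in a planar body from boundary measurements when the conductivities are complex. For any number of measurements and any two distinct conductivities with positive real parts, we obtain upper and lower bounds on the volume fraction, and we prove that no better bounds follow from the linear and quadratic null Lagrangians. They sharpen the bounds of Kang, Kim, Lee, Li and Milton. Under the assumptions of these authors they converge to the true volume fraction when the inclusion consists of finitely many Jordan domains. For general measurable inclusions no method can converge: if the ratio of the conductivities is nonreal and close to a negative number other than $-1$, we construct inclusions which have the same Dirichlet-to-Neumann map and whose volume fractions fill almost all of $[0,1]$.
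\end{abstract}

\noindent{\footnotesize {\bf AMS subject classifications}. 35R30, 35J25, 35B27}

\section{Introduction}

In the size estimation problem of electrical impedance tomography one asks how much of a body is occupied by an unknown inclusion, given finitely many measurements of voltage and current on the boundary. We study planar bodies at a fixed frequency, so that the conductivities are complex.

Let $\GO\subset\RR^2$ be a bounded simply connected Lipschitz domain and $D\subset\GO$ a measurable set. We call $D$ phase 1 and its complement phase 2, and denote their characteristic functions by $\chi_1$ and $\chi_2$. The conductivity is
\begin{equation}\label{sigma}
\Gs=\Gs_1\chi_1+\Gs_2\chi_2,\qquad \Gs_1\ne\Gs_2,\quad \re\Gs_1>0,\quad \re\Gs_2>0 .
\end{equation}
A voltage $\phi\in H^{1/2}(\p\GO)$ produces the potential $u$ with
\begin{equation}\label{PDE}
\nabla\cdot\Gs\nabla u=0\quad\text{in }\GO,\qquad u=\phi\quad\text{on }\p\GO,
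\end{equation}
and the current $q=\Gs\nabla u\cdot n$ is measured. We know $\Gs_1$, $\Gs_2$ and $N$ pairs $(\phi_j,q_j)$, and we want to bound the volume fraction $f_1=|D|/|\GO|=1-f_2$.

Size estimates based on elliptic estimates go back to Kang--Seo--Sheen \cite{KSS} and Alessandrini--Rosset--Seo \cite{ARS}, and were extended to complex conductivities by Beretta--Francini--Vessella \cite{BFV}. Bounds with explicit constants come from null Lagrangians, that is, from integrals over $\GO$ which can be read off on $\p\GO$. For real conductivities and two measurements, Kang--Kim--Milton \cite{KKM} derived such bounds by the translation method of Murat--Tartar and Lurie--Cherkaev (see \cite{Mbook}). For complex conductivities, Thaler--Milton \cite{TM} treated one measurement by the splitting method of \cite{MN}. Kang--Kim--Lee--Li--Milton \cite{KKLLM} treated two measurements by the translation method, assuming
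\begin{equation}\label{generic}
|\Gs_1|\ne|\Gs_2|,\qquad \Gs_1/\Gs_2\notin\RR .
\end{equation}
They select special translations by a rank condition and optimize over two angles. Their bounds are very accurate in numerical tests, but are not shown to be optimal.

In this paper we first find the optimal bounds of this kind. For every $N$, and without \eqref{generic}, a small semidefinite program gives an interval $[f_-,f_+]$ which contains $f_1$ (Theorem \ref{thm:bounds}). It is contained in the interval of \cite{KKLLM}, and the inclusion can be strict. It cannot be shortened: for nondegenerate data, each of its interior points is the volume fraction of a body with exactly the same linear and quadratic null Lagrangians (Theorem \ref{thm:opt}). The shape of this body is allowed to differ from that of $\GO$. Under \eqref{generic}, both bounds tend to $f_1$ as $N\to\infty$ if $D$ is a finite union of Jordan domains with disjoint closures (Theorem \ref{thm:conv}).

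One would like to have bounds which converge for every measurable $D$. For real conductivities nothing rules this out, because the Dirichlet-to-Neumann map $\phi\mapsto q$ determines $D$ by the theorem of Astala--P\"aiv\"arinta \cite{AP}. For complex conductivities uniqueness is known under regularity assumptions \cite{Fr,Bu}. Our main result shows that in general such bounds do not exist, whatever method is used.

\begin{thm}\label{thm:main}
Let $\rho>0$, $\rho\ne1$ and $0<\delta<1/2$. There is $\eps>0$ with the following property. If $\Gs_1/\Gs_2\notin\RR$ and $|\Gs_1/\Gs_2+\rho|<\eps$, then every $\GO$ contains relatively compact measurable inclusions $D_f$, $\delta\le f\le1-\delta$, which satisfy $|D_f|=f|\GO|$ and all have the same Dirichlet-to-Neumann map.
\end{thm}

Ratios near the negative axis describe mixtures of a metal and a dielectric with small losses, and those in the theorem satisfy \eqref{generic} if $\eps$ is small. In particular, the theorem of Astala--P\"aiv\"arinta fails for complex conductivities, even for uniformly elliptic scalar ones with two values. To our knowledge this is new. The classical counterexamples \cite{GLU} are anisotropic and degenerate, and the recent example \cite{OAI} with real bounded scalar conductivities is three-dimensional.

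The proof constructs a medium which reproduces an infinite resistor network exactly, and in which every potential is constant on a fixed open set. Such a medium violates unique continuation; for planar elliptic systems this possibility is known, see \cite{IVV}. We rely on the synthesis of planar networks by Milton--Seppecher \cite{MS}. The imitation of networks by media of high contrast follows an idea of Camar-Eddine--Seppecher \cite{CS}, and the final passage to two phases is in the spirit of convex integration with constraints \cite{MSv}.

Section \ref{sec:null} introduces the null Lagrangians, Section \ref{sec:bounds} derives the bounds, and Section \ref{sec:opt} proves their optimality. Section \ref{sec:conv} deals with convergence and gives an example. Theorem \ref{thm:main} is proved in Section \ref{sec:non}, using three lemmas whose proofs are in the appendix.

\section{Fields and null Lagrangians}\label{sec:null}

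We will need anisotropic media in Section \ref{sec:non}. Let $\Mcal$ be the set of complex symmetric $2\times2$ matrices with positive definite real part. A \emph{conductivity} is a measurable function with values in a compact subset of $\Mcal$. Dot products are bilinear, and $(a,b)^\perp=(-b,a)$. A \emph{field} is a map $U=(u,v)\in H^1(\GO;\CC^2)$ with
\begin{equation}\label{field}
\nabla v=(\Gs\nabla u)^\perp .
\end{equation}
The solutions of \eqref{PDE} are the first components of fields, and $q$ is the tangential derivative of $v$. So a measurement is the boundary value of a field, up to a constant in $v$. For scalar $\Gs$, equation \eqref{field} reads $\p v=-i\Gs\,\p u$, $\bar\p v=i\Gs\,\bar\p u$, where $\p$ and $\bar\p$ are the derivatives in $z=x+iy$ and $\bar z$.

\begin{lem}\label{lem:energy}
Let $\re\Gs(x)\ge\lambda(x)I>0$, let $(\tilde u,\tilde v)\in H^1(\GO;\CC^2)$, and let $r=\nabla\tilde v-(\Gs\nabla\tilde u)^\perp$ be its residual. The solution $u$ with the boundary values of $\tilde u$ satisfies
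$\int\lambda|\nabla(u-\tilde u)|^2\le\int|r|^2/\lambda$.
\end{lem}

\begin{proof}
Let $e=u-\tilde u\in H^1_0$. Since $\int\nabla\bar e\cdot(\nabla\tilde v)^\perp=0$, we have $\int\nabla\bar e\cdot\Gs\nabla e=-\int\nabla\bar e\cdot r^\perp$. Take real parts and use the Cauchy--Schwarz inequality.
\end{proof}

Now let $\Gs$ be given by \eqref{sigma}, and let $(u_j,v_j)$, $1\le j\le N$, be the measured fields. Collect the real and imaginary parts of the $u_j$ in a vector $w\in\RR^{2N}$, and those of the $v_j$ in $\tilde w\in\RR^{2N}$. Put
\[
W=\begin{bmatrix}w\\ \tilde w\end{bmatrix},\qquad \xi=w_x+iw_y\in\CC^{2N},\qquad Z=W_x+iW_y\in\CC^{4N}.
\]
Let $S_p$ be the real $2N\times2N$ matrix which represents multiplication by $\Gs_p$ on $\CC^N$. Then \eqref{field} says that
\[
Z=T_p\,\xi\quad\text{in phase }p,\qquad T_p:=\begin{bmatrix}I\\ iS_p\end{bmatrix}.
\]
Let $\la\cdot\ra$ be the average over $\GO$. The linear and quadratic null Lagrangians are the entries of $m=\la Z\ra$ and of the real antisymmetric matrix $B=\im\la ZZ^*\ra$:
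\begin{equation}\label{data}
m=\frac1{|\GO|}\int_{\p\GO}W(n_1+in_2)\,ds,\qquad
B_{kl}=\la\det(\nabla W_l,\nabla W_k)\ra=\frac1{|\GO|}\int_{\p\GO}W_l\,dW_k .
\end{equation}
The bounds of \cite{KKM,TM,KKLLM} use the measurements only through $m$ and $B$.

As in the splitting method \cite{MN,TM}, we consider the Gram matrices of $1,\xi_1,\dots,\xi_{2N}$ in the two phases:
\begin{equation}\label{gram}
G_p=\begin{bmatrix}f_p&m_p^*\\ m_p&H_p\end{bmatrix}\ge0,\qquad m_p=\la\chi_p\xi\ra,\quad H_p=\la\chi_p\xi\xi^*\ra .
\end{equation}
They satisfy
\begin{equation}\label{split}
m=T_1m_1+T_2m_2,\qquad B=\im\,(T_1H_1T_1^*+T_2H_2T_2^*).
\end{equation}
Since $S_1-S_2$ is invertible, $m$ determines $m_1$ and $m_2$.

\section{Translation bounds}\label{sec:bounds}

Let $\Ical$ be the set of $f\in[0,1]$ for which there are Hermitian matrices $H_1,H_2$ such that
\begin{equation}\label{SDP}
\begin{bmatrix}f&m_1^*\\ m_1&H_1\end{bmatrix}\ge0,\qquad
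\begin{bmatrix}1-f&m_2^*\\ m_2&H_2\end{bmatrix}\ge0,\qquad
\im\,(T_1H_1T_1^*+T_2H_2T_2^*)=B .
\end{equation}
This set depends only on $\Gs_1,\Gs_2,m$ and $B$.

The real linear combinations of the Jacobians $\det(\nabla W_l,\nabla W_k)$ are the expressions $Z^*(iR)Z$, with $R$ real and antisymmetric. The average of such an expression is $R:B=\sum R_{kl}B_{kl}$, and in phase $p$ it equals $\xi^*\Lcal_p\xi$, where $\Lcal_p=T_p^*(iR)T_p$. We call $R$ a \emph{translation} if $\Lcal_1\ge0$ and $\Lcal_2\ge0$.

\begin{thm}\label{thm:bounds}
The set $\Ical$ is a closed interval $[f_-,f_+]$, and $f_-\le f_1\le f_+$. A number $f\in(0,1)$ belongs to $\Ical$ if and only if
\begin{equation}\label{dual}
\frac{m_1^*\Lcal_1m_1}{f}+\frac{m_2^*\Lcal_2m_2}{1-f}\le R:B\qquad\text{for every translation }R .
\end{equation}
\end{thm}

\begin{proof}
We have $f_1\in\Ical$ by \eqref{gram} and \eqref{split}, and the conditions \eqref{SDP} are convex in $(f,H_1,H_2)$. For Hermitian $C_1,C_2$ put $\Pi(C_1,C_2)=\im\sum_pT_pC_pT_p^*$. Then
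\begin{equation}\label{pairing}
R:\Pi(C_1,C_2)=\tr(\Lcal_1C_1)+\tr(\Lcal_2C_2).
\end{equation}
The dissipated power $\sum_j\re\det(\nabla\bar u_j,\nabla v_j)$ gives a translation with $\Lcal_p=(\re\Gs_p)I$. For this translation \eqref{pairing} bounds the matrices $H_p$ in \eqref{SDP}, so $\Ical$ is compact. It also shows that the convex cone $\mathcal K=\{\Pi(C_1,C_2):C_1,C_2\ge0\}$ is closed. By \eqref{pairing}, the translations form the dual cone of $\mathcal K$. Taking Schur complements, we see that $f\in(0,1)$ lies in $\Ical$ exactly when
\[
B-\Pi\Big(\frac{m_1m_1^*}{f},\frac{m_2m_2^*}{1-f}\Big)\in\mathcal K .
\]
By the bipolar theorem this is \eqref{dual}.
\end{proof}

Let us compare this with earlier bounds. Since $\Ical$ is either $\{f_1\}$ or the closure of its interior, it is enough to consider $0<f<1$. For each choice of the parameters in \cite[Section 3]{KKLLM}, the translated energy density is a combination of Jacobians which is nonnegative in both phases. It therefore corresponds to a translation $R$. The bounds of \cite{KKLLM} are deduced from the inequality which says that $R:B$ is at least the minimum of the translated energy over fields that are constant in each phase and have the measured average. The left side of \eqref{dual} is the energy of one such field, for the volume fraction $f$. Hence every $f\in\Ical$ satisfies all the bounds of \cite{KKLLM}. The same argument applies to \cite{KKM}. For $N=1$, \eqref{SDP} is the positivity test of \cite{TM} in Hermitian form.

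Under \eqref{generic} some translations give bounds in closed form. For one measurement, bounds of this type are in \cite{TM}.

\begin{cor}\label{cor:explicit}
Assume \eqref{generic}, and let $\mathcal S$ be the complex span of $u_1,\dots,u_N$. For $u\in\mathcal S$ the numbers $\la\chi_p\,\p u\ra$ and $\la\chi_p|\p u|^2\ra$ are determined by $m$ and $B$. Moreover
\begin{equation}\label{explicit}
f_-\ge\max_{u\in\mathcal S}\frac{|\la\chi_1\p u\ra|^2}{\la\chi_1|\p u|^2\ra},\qquad
f_+\le1-\max_{u\in\mathcal S}\frac{|\la\chi_2\p u\ra|^2}{\la\chi_2|\p u|^2\ra},
\end{equation}
where $0/0=0$, and consequently
\begin{equation}\label{width}
f_+-f_-\le\min_{u\in\mathcal S}\la\chi_1|1-\p u|^2\ra+\min_{u\in\mathcal S}\la\chi_2|1-\p u|^2\ra .
\end{equation}
\end{cor}

\begin{proof}
Put $a=\p u$ and $b=\bar\p u$. Then
\begin{gather*}
\tfrac i2\det(\nabla u,\nabla\bar u)=|a|^2-|b|^2,\qquad
\tfrac i2\det(\nabla v,\nabla\bar v)=|\Gs|^2(|a|^2-|b|^2),\\
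\det(\nabla\bar u,\nabla v)=2\Gs(|a|^2+|b|^2).
\end{gather*}
Since $|\Gs_1|\ne|\Gs_2|$, the first two identities express $\chi_p(|a|^2-|b|^2)$ as a real combination of Jacobians. Since $\Gs_1/\Gs_2\notin\RR$, the real and imaginary parts of the third do the same for $\chi_p(|a|^2+|b|^2)$. So $\chi_p|a|^2$ is a translation, and \eqref{dual} gives \eqref{explicit}. The $p$-th maximum in \eqref{explicit} equals $f_p-\min_{\mathcal S}\la\chi_p|1-\p u|^2\ra$, which gives \eqref{width}.
\end{proof}

\section{Optimality of the bounds}\label{sec:opt}

\begin{thm}\label{thm:opt}
Let $G_1,G_2$ be positive definite Hermitian matrices of size $2N+1$ whose upper left entries add up to $1$. There is a polygonal body, each of whose phases is a square, with $N$ fields whose Gram matrices are $G_1$ and $G_2$. Consequently, for any given measurements the following hold.
\begin{itemize}
\item[(i)] For every $f\in[f_-,f_+]$, the triple $(f,m,B)$ is a limit of the corresponding triples of two-phase bodies.
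\item[(ii)] If $1,\xi_1,\dots,\xi_{2N}$ are linearly independent in each phase, then every $f\in(f_-,f_+)$ is the volume fraction of a body with fields that give exactly the same $m$ and $B$.
\end{itemize}
\end{thm}

\begin{proof}
Write $G_p$ as in \eqref{gram}, and put $r_p=\sqrt{f_p}$, $Q_1=(-r_1,0)^2$ and $Q_2=(0,r_2)^2$. Let $e_p$ be a vector of $2N$ polynomials in $\bar z$ which are orthonormal in $L^2(Q_p)$ and have mean zero there. Define
\[
\xi^{(p)}=\frac{m_p}{f_p}+\Big(H_p-\frac{m_pm_p^*}{f_p}\Big)^{1/2}e_p .
\]
Being a polynomial in $\bar z$, this equals $w_x+iw_y$ for a vector $w$ of real harmonic polynomials. We thus obtain $N$ polynomial fields for the constant conductivity $\Gs_p$, whose Gram matrix in $L^2(Q_p)$ is $G_p$. We normalize them to vanish at the origin.

Translate $Q_1$ upwards by a small $t>0$. The two squares then share a segment of length $t$ and form a polygon $\GO_t$ of area $1$. We put phase $p$ in the $p$-th square. Multiply the polynomial fields by a cutoff function which vanishes for $|z|\le2t$, equals $1$ for $|z|\ge3t$, and has gradient $O(1/t)$. This gives Lipschitz maps on $\GO_t$ whose residuals are bounded and supported in $|z|\le3t$. By Lemma \ref{lem:energy}, the fields in $\GO_t$ with the same boundary voltages have Gram matrices $\Psi_t(G_1,G_2)=(G_1,G_2)+O(t)$.

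Now let the pair of matrices vary in a small closed ball about the given pair, keeping the upper left entries fixed. The map $\Psi_t$ is continuous, preserves these entries, and converges uniformly to the identity. By Brouwer's theorem its image contains the center of the ball when $t$ is small.

For (i), approximate the matrices in \eqref{SDP} by positive definite ones and use \eqref{split}. In (ii) the true Gram matrices are positive definite. Any $f\in(f_-,f_+)$ is a convex combination of $f_1$ and a point of $\Ical$, with positive weight on $f_1$. So \eqref{SDP} has a positive definite solution for this $f$.
\end{proof}

\section{Convergence of the bounds}\label{sec:conv}

\begin{thm}\label{thm:conv}
Assume \eqref{generic}, and let $D$ be a finite union of Jordan domains with disjoint closures. Suppose that $\phi_1,\phi_2,\dots$ span a dense subspace of $H^{1/2}(\p\GO)$ modulo constants. Then the bounds $f_-$ and $f_+$ obtained from the first $N$ measurements tend to $f_1$ as $N\to\infty$.
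\end{thm}

\begin{proof}
Let $g\in H^1_{\rm loc}(\RR^2)$ be the complex conjugate of the Cauchy transform of $\chi_1$, so that $\p g=\chi_1$. Then $\bar\p g$ is antiholomorphic and square integrable in $D$. On a Jordan domain, polynomials are dense in the square integrable holomorphic functions (Farrell--Markushevich, see \cite[Chapter I]{Gaier}). By Runge's theorem the same holds on $D$. So for $t>0$ there is a polynomial $P$ in $\bar z$ with $\|\bar\p(g-P)\|_{L^2(D)}<t$. Define $\tilde u,\tilde v$ by
\[
\Gs_2\tilde u+i\tilde v=z,\qquad \Gs_2\tilde u-i\tilde v=k(g-P),\qquad k=\frac{\Gs_2-\Gs_1}{\Gs_2+\Gs_1}.
\]
Then
\[
\p\tilde u=\frac{1+k\chi_1}{2\Gs_2},\qquad \p\tilde v=-i\Gs\,\p\tilde u,\qquad
\bar\p\tilde v=i\Gs_2\bar\p\tilde u=\frac{ik}2\,\bar\p(g-P).
\]
So the residual vanishes outside $D$ and has $L^2$ norm $O(t)$. By Lemma \ref{lem:energy} there is a solution $u$ such that $\p u$ is within $O(t)$, in $L^2(\GO)$, of $(1+k\chi_1)/(2\Gs_2)$. This function is a nonzero constant in each phase. For large $N$ we can approximate $u$ in $H^1$ modulo constants by elements of $\mathcal S$. Hence both terms in \eqref{width} tend to zero.
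\end{proof}

We now show that the improvement over \cite{KKLLM,TM} can be strict. Assume \eqref{generic}, let $\GO$ be the unit disk and $D$ a concentric disk, and take $\phi_1=z+z^2$ and $\phi_2=z^2$. The solution with boundary value $z^n$ is $\alpha_nz^n$ in $D$ and $\beta_nz^n+\gamma_n\bar z^{-n}$ outside $D$, with nonzero coefficients. So $\p(u_1-u_2)$ is a nonzero constant in each phase, and \eqref{width} gives $f_-=f_+=f_1$.

For either measurement alone, the constant $1$ is not in the span of the components of $\xi$ in either phase. Then \eqref{SDP} holds with the true $H_p$ for all $f$ near $f_1$, and the bounds of \cite{TM} are not exact.

Neither are those of \cite{KKLLM}. In the notation of \cite[Section 3]{KKLLM}, equality in their basic inequality forces
\[
\begin{bmatrix}\widetilde{\bf D}&\mathcal R\\-\mathcal R&\widetilde{\bf D}\end{bmatrix}
\begin{bmatrix}k_1{\bf v}_1+k_2{\bf v}_2\\k_3{\bf v}_1+k_4{\bf v}_2\end{bmatrix}
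\]
to be constant, and their matrix $\mathcal R$ is invertible. Outside $D$, the vector ${\bf v}_1$ has a nonzero term ${\bf v}$ which is homogeneous of degree $-2$, and ${\bf v}_2$ has none. These terms give $(k_1^2+k_3^2)\mathcal R{\bf v}=0$, so $k_1=k_3=0$. The terms of degree $1$ then give $k_2=k_4=0$. Thus their matrix inequality is strict for all angles $\theta_1,\theta_2$. By compactness, their interval contains a neighborhood of $f_1$.

\section{Inclusions whose size cannot be measured}\label{sec:non}

A conductivity $\Gs$ with two fields $U_1,U_2$ is a \emph{nondegenerate pair} in an open set if $\Gs$ is smooth and $\det(\nabla u_1,\nabla u_2)\ne0$ there. It is a \emph{regular pair} if it is nondegenerate in an open subset of full measure. Fields and regular pairs are preserved by orientation preserving, piecewise smooth, bi-Lipschitz changes of variables $\Psi$, if $\Gs$ is replaced by $D\Psi\,\Gs\,D\Psi^T/\det D\Psi$. We use the word polygon also for images of polygons under such maps.

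For closed curves $U=(u,v)$ and $\hat U=(\hat u,\hat v)$ in $\CC^2$, define the bracket
\[
[U,\hat U]=\oint u\,d\hat v .
\]
For boundary values of fields it equals $\int\nabla u\cdot\Gs\nabla\hat u$. We call two closed curves $U_1,U_2$ \emph{admissible} if
\begin{equation}\label{adm}
[U_1,U_2]=[U_2,U_1],\qquad \re[\bar U,U]>0\quad\text{for }U=a_1U_1+a_2U_2,\ (a_1,a_2)\in\CC^2\setminus\{0\}.
\end{equation}
These conditions express reciprocity and dissipation. The first lemma says that complex media obey no other constraint. Note that it allows the curves to be constant on part of the boundary.

\begin{lem}\label{lem:fill}
Any two admissible piecewise linear curves, defined on the boundary of a polygon, are the boundary values of a regular pair in the polygon.
\end{lem}

\begin{lem}\label{lem:glue}
Let $Q$ be a polygon or a disk, $\Gamma\subset Q$ a smooth Jordan curve, and $(\Gs,U_1,U_2)$ a nondegenerate pair in an annular neighborhood $A\subset Q$ of $\Gamma$. Let $U_1^n,U_2^n$ be fields in $Q$ for conductivities $\Gs^n$, with $\Gs^n\to\Gs$ in $C^\infty_{\rm loc}(A)$ and $u_j^n\to u_j$ in $L^2(A)$. There is a smaller annular neighborhood $A'$ of $\Gamma$ in which, for large $n$ and after adding constants to the $v_j^n$, there is a nondegenerate pair that agrees with $(\Gs,U_1,U_2)$ near the outer boundary and with $(\Gs^n,U_1^n,U_2^n)$ near the inner boundary. Its conductivity tends to $\Gs$ uniformly in $A'$.
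\end{lem}

We use the standard properties of H-convergence \cite{Tartar}, which apply because a complex equation is a real elliptic system. On conductivities with values in a fixed compact subset of $\Mcal$, H-convergence is metrizable and local. It follows from convergence almost everywhere, and it implies weak $H^1$ convergence of the solutions of Dirichlet problems. A \emph{composite} is a constant H-limit of conductivities of the form \eqref{sigma}. A composite of composites is again a composite.

\begin{lem}\label{lem:comp}
Let $\Ocal$ be relatively compact in $\Mcal$, and let $\rho>0$, $\rho\ne1$. If $\re\Gs_p>0$ and $(\Gs_1,\Gs_2)$ is close enough to $(i\rho,-i)$ or to $(-i\rho,i)$, then every matrix in $\Ocal$ is a composite.
\end{lem}

On the unit disk $\DD$ we use the conformal coordinates $z=e^{2\pi i(x+iy)}$, with $x\in\RR/\mathbb Z$ and $y>0$. For $h_0=2^{-j_0}$, the \emph{dyadic decomposition} of $\DD$ consists of the cap $\{y\ge h_0\}$ and the rectangles
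\[
[kh,(k+1)h]\times[h/2,h],\qquad h=h_0,\ h_0/2,\ h_0/4,\dots
\]
The corners of the rectangles are its nodes. The lower side of a rectangle consists of two edges.

\begin{prop}\label{prop:cloak}
There are a conductivity in $\DD$ and an open polygon $\Sigma\Subset\DD$ with the following properties.
\begin{itemize}
\item[(a)] Every field in $\DD$ is constant in $\Sigma$.
\item[(b)] Almost every point of $\DD\setminus\Sigma$ has a neighborhood with a nondegenerate pair $U_1,U_2$ for this conductivity, such that every field in $\DD$ equals there a linear combination of $U_1,U_2$ plus a constant.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: a resistor network.} Regard the dyadic decomposition with $h_0=1/4$ as a network of unit resistors. Each node has three or four edges, and each face has four or five. For a complex function $\varphi$ on the nodes, let $\Ecal(\varphi)$ be the sum of the squared moduli of its increments along the edges. If $\varphi$ is discrete harmonic, it has a conjugate $\varphi^*$ on the faces: crossing an oriented edge from right to left changes $\varphi^*$ by the increment of $\varphi$ along that edge.

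Thicken the network. Replace each node with $d$ edges by a small $d$-gon, and each edge by a thin quadrilateral which joins sides of two of these $d$-gons. What is left of each face is again a polygon. Each vertex of the new decomposition belongs to one node $\nu$ and one face $F$, and we give it the value $U=(\varphi(\nu),\varphi^*(F))$. Thus $u$ takes one value at the vertices of a node polygon, and $v$ takes one value at the vertices of a face polygon. If $\varphi$ has increment $c$ along an edge, the values at the vertices of its quadrilateral are, counterclockwise and up to a constant,
\begin{equation}\label{square}
(0,0),\quad(c,0),\quad(c,c),\quad(0,c).
\end{equation}
Cut each node polygon and each face polygon into triangles by diagonals from one vertex; the diagonals may be bent. The triangles and the quadrilaterals are called cells. We make all choices in a dyadically self-similar way, so that there are finitely many kinds of cells up to translation and dilation in $(x,y)$.

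\emph{Step 2: values on the sides.} Along each oriented side $s$ of a cell the increment of $U$ is $c_s(1,0)$ or $c_s(0,1)$, where $c_s$ is linear in $\varphi$. On the first third of $s$ we keep $U$ constant. On the second third we let $U$ run through $c_s$ times a fixed real polygonal loop. On the last third we let $U$ move linearly to its final value. Suppose the loop has signed area $\alpha$ as seen from one of the adjacent cells, that is, when the boundary of that cell is traversed counterclockwise. For two harmonic functions $\varphi,\hat\varphi$, the loop contributes $\alpha c_s\hat c_s$ to the bracket $[U,\hat U]$ of that cell, and $-\alpha c_s\hat c_s$ to that of the other. The linear pieces contribute $c\hat c$ for a quadrilateral, by \eqref{square}. They contribute nothing for a triangle, since $u$ or $v$ is constant along all of them.

Consider a node or face polygon with sides $s_1,\dots,s_d$ and increments $c_1,\dots,c_d$, numbered from the vertex where the diagonals start. Put $b_i=c_1+\dots+c_i$ and $\alpha_i=3^{1-i}/8$. For $2\le i\le d-1$ let $\Delta_i$ be the triangle which has $s_i$ as the side opposite to that vertex. Give the loop on each $s_i$ the area $1/8$ as seen from the polygon. Give the loop on the diagonal between $\Delta_i$ and $\Delta_{i+1}$, whose increment is $b_i$, the area $\alpha_i$ as seen from $\Delta_{i+1}$.

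Up to a constant, the values on $\p\Delta_i$ are $b_{i-1}\gamma_1+c_i\gamma_2$, with two fixed real curves $\gamma_1,\gamma_2$. Their brackets are symmetric, and for $i<d-1$
\[
[\bar U,U]=\alpha_{i-1}|b_{i-1}|^2+\tfrac18|c_i|^2-\alpha_i|b_{i-1}+c_i|^2\ge\tfrac13\alpha_{i-1}\big(|b_{i-1}|^2+|c_i|^2\big).
\]
For $i=d-1$ the negative term is replaced by a positive one. So $\gamma_1,\gamma_2$ are admissible. On a quadrilateral the values are $c\gamma_1$ up to a constant, and $[\gamma_1,\gamma_1]=1-4/8>0$. Here we obtain admissible curves by taking for $\gamma_2$ a real loop of positive area, traversed on a segment where $\gamma_1$ is constant.

Finally, cut off from one cell a small triangle $\Sigma$ whose base lies in the first third of a side. Let $U$ be constant on $\overline\Sigma$. This does not change any bracket.

\emph{Step 3: filling the cells.} Apply Lemma \ref{lem:fill} once to each kind of cell, and put $\Gs=I$ in $\Sigma$. There are finitely many kinds, so this defines a conductivity in $\DD$. Let $\varphi$ be harmonic with $\Ecal(\varphi)<\infty$. In each cell, the values from Step 2 extend as a linear combination of the regular pair of that cell plus a constant. The extensions match on common sides. By the conformal invariance of the Dirichlet integral, the resulting map $U^\varphi$ satisfies $\int_\DD|\nabla U^\varphi|^2\le C\Ecal(\varphi)$. So $U^\varphi=(u^\varphi,v^\varphi)$ is a field in $\DD$, and it has the properties in (a) and (b).

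\emph{Step 4: these fields are dense.} For a function $\varphi$ on the nodes, let $\varphi_j$ be the step function on $\RR/\mathbb Z$ which equals $\varphi(k2^{-j},2^{-j})$ on $[k2^{-j},(k+1)2^{-j})$. Then $\|\varphi_{j+1}-\varphi_j\|_{L^2}^2\le C2^{-j}\Ecal(\varphi)$. Hence every finitely supported $g$ satisfies
\[
\|g_j\|^2_{L^2}\le C2^{-j}\Ecal(g).
\]
So the completion $\mathcal H$ of the finitely supported functions in the norm $\Ecal^{1/2}$ is a space of functions, and the same inequality holds in $\mathcal H$.

Let $\phi$ be a Lipschitz function on $\RR/\mathbb Z$. The function $\varphi^0(x,y)=\phi(x)$ on the nodes has finite energy. Subtracting its $\Ecal$-orthogonal projection onto $\mathcal H$, we get a harmonic $\varphi$ of finite energy with $\varphi_j\to\phi$ in $L^2$. The trace inequality in the finitely many kinds of cells gives
\[
\|u^\varphi(\cdot,2^{-j})-\varphi_j\|_{L^2}^2\le C2^{-j}\Ecal(\varphi).
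\]
Therefore $u^\varphi$ is the solution with boundary value $\phi$. Lipschitz functions are dense in $H^{1/2}(\p\DD)$, and the conditions in (a) and (b) define closed subspaces of $H^1$. So they hold for all fields.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the conductivity $\Gs$ of Proposition \ref{prop:cloak}. After a diffeomorphism of $\overline\DD$ we may assume $|\Sigma|>(1-\delta/2)|\DD|$. Let $\Ocal$ be an open, relatively compact subset of $\Mcal$ which contains the values of $\Gs$. Multiplying $\Gs_1$ and $\Gs_2$ by a common constant does not change the solutions. If $\eps$ is small, we may therefore assume by Lemma \ref{lem:comp} that every matrix in $\Ocal$ is a composite.

We now replace $\Gs$ by a two-phase conductivity, keeping property (a). By (a) we may put phase 2 in $\Sigma$ without changing any field. Let $O_0$ be the open set of points of $\DD\setminus\overline\Sigma$ which have a neighborhood as in (b). Choose finitely many disjoint closed disks, each inside such a neighborhood, which cover at least half of $O_0$.

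Let $Q$ be one of these disks and $Q'$ the concentric disk of half the radius. In $Q'$, the conductivity $\Gs$ is a limit almost everywhere of piecewise constant functions with values in $\Ocal$. So it is the H-limit of two-phase conductivities $\Gs^n$. In $Q\setminus Q'$ let $\Gs^n$ be polynomials which tend to $\Gs$ in $C^\infty$. The solutions $u_j^n$ in $Q$ with the boundary values of $u_j$ tend to $u_j$ in $L^2(Q)$. Their Jacobian is real analytic in the open annulus and, for large $n$, not identically zero. So it vanishes there only on a relatively closed null set. Lemma \ref{lem:glue} now gives a conductivity in $Q$ and two fields such that
\begin{itemize}
\item they agree with $(\Gs,U_1,U_2)$ near $\p Q$;
\item the conductivity is two-phase in $Q'$;
\item in $Q\setminus Q'$ they form a regular pair, with conductivity in $\Ocal$.
\end{itemize}
By (b), every field in $\DD$ is a combination of $U_1,U_2$ and a constant in $Q$. Replacing it in $Q$ by the same combination of the new fields gives a field for the new conductivity, with the same values on $\p\DD$. By uniqueness for the Dirichlet problem, all fields for the new conductivity arise in this way.

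Do this in each of the disks. Then (a) still holds. Up to a null set, the conductivity is two-phase outside an open set $O_1\subset O_0$ with $|O_1|\le\frac78|O_0|$. In $O_1$ it takes values in $\Ocal$ and satisfies (b). So we can repeat the construction indefinitely. The conductivities stay in a fixed compact subset of $\Mcal$ and converge almost everywhere to a two-phase conductivity. The solutions of each Dirichlet problem converge in $H^1$, so the limit has property (a).

Finally, place scaled copies of this two-phase disk in finitely many disjoint closed disks in $\GO$ which cover more than $(1-\delta/2)|\GO|$. Put phase 2 elsewhere. Let $D_0$ be the resulting phase 1, and let $\Sigma'$ be the union of the copies of $\Sigma$. Then $|\Sigma'|>(1-\delta)|\GO|$ and $|D_0|<\delta|\GO|$. Every field in $\GO$ has zero gradient in $\Sigma'$. So for any measurable $E\subset\Sigma'$ it is also a field for the inclusion $D_0\cup E$. All these inclusions have the same Dirichlet-to-Neumann map, and their volume fractions cover $[\delta,1-\delta]$.
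\end{proof}

\section*{Conclusion}

The interval $[f_-,f_+]$ is all that the linear and quadratic null Lagrangians of any number of measurements say about the volume fraction. Under \eqref{generic} it shrinks to a point for inclusions made of finitely many Jordan domains. For measurable inclusions, even the complete boundary data may say almost nothing about the volume fraction.

Two questions are not settled here. First, we do not know the best bounds for a fixed $\GO$ and given Cauchy data; these may use more information than $m$ and $B$. Second, we have proved non-uniqueness only for ratios $\Gs_1/\Gs_2$ near the negative axis, with no explicit $\eps$. We do not know whether it occurs for every nonreal ratio.

\appendix
\section{Proofs of Lemmas \ref{lem:fill}, \ref{lem:glue} and \ref{lem:comp}}

We begin with a way of preserving the symmetry of $\Gs$. If smooth maps $U_1,U_2$ satisfy $\det(\nabla u_1,\nabla u_2)\ne0$, then \eqref{field} for these two maps defines a matrix $\Gs$. It is symmetric exactly when $du_1\wedge dv_2=du_2\wedge dv_1$, that is, when the form
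\[
\beta=u_2\,dv_1+v_2\,du_1
\]
is closed. Conversely, if $du_1\wedge dv_1\ne0$, then each function $\Phi$ determines a map $U_2$ through $\beta=d\Phi$.

Suppose that the Jacobian is nonzero and $\Gs\in\Mcal$ along a compact smooth curve. Then we can arrange $du_1\wedge dv_1\ne0$ near the curve by replacing $U_1$ with $U_1+cU_2$. Indeed, the polynomial $c\mapsto\nabla(u_1+cu_2)\cdot\Gs\nabla(u_1+cu_2)$ has the nonzero discriminant $-4\det\Gs\,\det(\nabla u_1,\nabla u_2)^2$. Its roots thus depend smoothly on the point of the curve, and sweep out a null set in $\CC$.

\begin{proof}[Proof of Lemma \ref{lem:glue}]
By interior regularity, $U_j^n\to U_j$ in $C^\infty_{\rm loc}(A)$ for suitable constants in the $v_j^n$. After the same linear substitution in all the pairs, we have $du_1\wedge dv_1\ne0$ on the closure of an annular neighborhood $A'\Subset A$ of $\Gamma$. The form $\beta^n$ of the $n$-th pair is closed in $Q$, so $\beta^n=d\Phi^n$. Hence $\beta=d\Phi$ in $A$, and we may assume $\Phi^n\to\Phi$ in $C^\infty_{\rm loc}(A)$. Let $\zeta$ be a smooth function equal to $0$ near the outer boundary of $A'$ and to $1$ near the inner boundary. Put
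\[
\tilde U_1=U_1+\zeta(U_1^n-U_1),\qquad\tilde\Phi=\Phi+\zeta(\Phi^n-\Phi),
\]
and define $\tilde U_2$ by $d\tilde\Phi=\tilde u_2\,d\tilde v_1+\tilde v_2\,d\tilde u_1$. Then $\tilde U_j\to U_j$ in $C^1(\overline{A'})$. The matrix determined by $\tilde U_1,\tilde U_2$ is symmetric and tends to $\Gs$ uniformly. It lies in $\Mcal$ for large $n$, and the new pair has the required values near $\p A'$.
\end{proof}

Before Lemma \ref{lem:fill} we prove a nondegenerate version of it. We use the following result of Milton and Seppecher \cite[Theorem 3]{MS}, stated in terms of conductances. \emph{Every complex symmetric matrix $\Lambda$ with zero row sums and $\re\Lambda\ge0$ is the response matrix, from terminal potentials to terminal currents, of a finite planar network whose conductances have nonnegative real parts.} Their proof starts from any drawing of a nonplanar network and removes each crossing locally. So the network may be placed inside a Jordan curve, with the terminals on the curve in any prescribed order.

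\begin{lem}\label{lem:collar}
Let $Q$ be a polygon or a disk. Let $(\Gs,U_1,U_2)$ be nondegenerate near $\p Q$, smooth up to $\p Q$, and admissible on $\p Q$. Then there is a regular pair in $Q$ with the same boundary values.
\end{lem}

\begin{proof}
Choose a smooth Jordan curve $\Gamma_0\subset Q$ so close to $\p Q$ that the pair is nondegenerate on the closure of the region $A$ between the two curves. By Stokes' theorem it is admissible on $\Gamma_0$ if $A$ is thin enough.

\emph{Step 1: discrete data.} Divide $\Gamma_0$ into $2n$ equal arcs, called alternately electrodes and gaps. Let $\hat u_j$ be continuous, linear in arc length on the gaps, and equal on each electrode to the value of $u_j$ at its midpoint. Define $\hat v_j$ from $v_j$ in the same way, with electrodes and gaps exchanged. These functions are uniformly Lipschitz and converge uniformly. So $\hat U_j\to U_j$ in $H^{1/2}(\Gamma_0)$, and the brackets converge. Fix a smooth $\psi$ with $\oint u_1\,d\psi\ne0$, and discretize it like the $v_j$. Adding a multiple $o(1)$ of the result to $\hat v_2$, we make $\hat U_1,\hat U_2$ admissible for large $n$.

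Let $P_j\in\CC^n$ list the values of $\hat u_j$ on the electrodes, and let $J_j\in\CC^n$ list the increments of $\hat v_j$ along them. The entries of $J_j$ add up to zero, and $[\hat U_i,\hat U_j]=P_i\cdot J_j$. We claim that $J_j=\Lambda P_j$ for a matrix $\Lambda$ as above.

Consider the space of pairs $X=(P,J)$, with $P$ taken modulo constants and $\sum_kJ_k=0$. It carries the symplectic form $\omega(X,\hat X)=P\cdot\hat J-\hat P\cdot J$ and the conjugation $\tau(P,J)=(\bar P,-\bar J)$. Call a subspace positive if $\omega(\tau X,X)=2\re(\bar P\cdot J)$ is positive definite on it. By \eqref{adm}, the span $V$ of the two vectors $(P_j,J_j)$ is isotropic and positive. Hence $V\oplus\tau V$ is a $\tau$-invariant symplectic subspace, and so is its $\omega$-orthogonal complement. On the $\tau$-fixed vectors of this complement, $-i\omega$ is a real symplectic form. In a symplectic basis for it, the complement takes the same form as the whole space, so it contains a positive Lagrangian subspace $V'$, namely $\{J=P\}$. Now $V\oplus V'$ is a positive Lagrangian subspace of the whole space. It is therefore the graph of a matrix $\Lambda$ as claimed.

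\emph{Step 2: from the network to a medium.} Realize $\Lambda$ by a planar network inside $\Gamma_0$, with one terminal on each electrode. Thicken the network, so that the interior of $\Gamma_0$ is divided into three kinds of pieces without cusps:
\begin{itemize}
\item a small rectangle, of length $\ell_e$ and width $w_e$, on a straight part of each edge $e$;
\item a pad around each node, reaching the rectangles of its edges, where the pad of a terminal meets $\Gamma_0$ exactly in its electrode;
\item the remaining faces.
\end{itemize}
For $j=1,2$, take the network solution with terminal potentials $P_j$. Let $\tilde u_j$ equal the potential of the node on each pad, and let it be linear along each rectangle. By Kirchhoff's current law there is a stream function $\tilde v_j$ which is constant on each face, linear across each rectangle with increment equal to the current, and equal to $\hat v_j$ on the gaps. Extend $\tilde u_j$ to the faces and $\tilde v_j$ to the pads as Lipschitz functions, with $\tilde U_j=\hat U_j$ on $\Gamma_0$. In $A$ let $\tilde U_j-U_j$ be an extension of $\hat U_j-U_j$ which vanishes on $\p Q$ and tends to zero in $H^1(A)$.

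Let $c_e$ be the conductance of $e$, and let $t>0$. Define a conductivity in $Q$ by
\[
\Gs\ \text{ in }A,\qquad 1/t\ \text{ on pads},\qquad t\ \text{ on faces},\qquad (c_e+t)\ell_e/w_e\ \text{ on rectangles}.
\]
On the pads the residual of $\tilde U_j$ is bounded and $\lambda=1/t$. On the faces and rectangles it is $O(t)$, and $\lambda$ is at least a constant times $t$. Thus $\int_Q|r|^2/\lambda\le o(1)+C_nt$. Choose $t=t_n$ with $C_nt_n\to0$. By Lemma \ref{lem:energy}, the solutions in $Q$ with the boundary values of $u_j$ tend to $u_j$ in $H^1(A)$.

\emph{Step 3: exact boundary values.} Extend these conductivities by $I$ outside $Q$, and convolve them with sufficiently narrow Gaussians. We obtain real analytic conductivities $\Gs^n$ with $\Gs^n\to\Gs$ in $C^\infty_{\rm loc}(A)$, whose solutions still satisfy $u_j^n\to u_j$ in $H^1(A)$. For large $n$ the Jacobian of $u_1^n,u_2^n$ is analytic in $Q$ and not identically zero, so it vanishes only on a relatively closed null set. Lemma \ref{lem:glue} joins this pair to the given one.
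\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fill}]
After a change of variables, the polygon is $\DD$ and the given curves $\gamma=(\gamma_1,\gamma_2)$ are linear in $x$ on each interval $[kh_0,(k+1)h_0]$, for some $h_0=2^{-j_0}$. We prescribe two maps on the edges of the dyadic decomposition, and then fill each rectangle and the cap by Lemma \ref{lem:collar}.

\emph{Step 1: curves on one edge.} Near a node $(x_0,y_0)$ we prescribe
\begin{equation}\label{germ}
U_1=\gamma_1(x_0)+(x-x_0,\ y-y_0),\qquad U_2=\gamma_2(x_0)+(y-y_0,\ x_0-x),
\end{equation}
which is a nondegenerate pair for $\Gs=I$. On each edge we take smooth curves $E_1,E_2$ which agree with \eqref{germ} near the ends and satisfy $\det(E_1',E_2')\ne0$. Close these curves by the straight segments between their endpoints. We call the brackets of the resulting closed curves the \emph{excess} of the edge. On a horizontal edge of length $h$, oriented from left to right, we also require the excess to satisfy $[E_1,E_2]=[E_2,E_1]$, and its Hermitian form $\re[\bar E,E]$ to be negative definite and as small as we wish compared with $h^2$.

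Such curves exist. Start with any smooth curves which have the right ends and are constant on a middle interval, and insert smoothly parametrized loops there. The loop $E_1=(\cos t,0)$, $E_2=(0,c\sin t)$ changes $[E_1,E_2]-[E_2,E_1]$ by $\pi c$. The loop $E_j=c_j(\cos t,\pm\sin t)$ leaves this difference unchanged, and adds $\pm\pi|a_1c_1+a_2c_2|^2$ to the Hermitian form. So the difference and the form can be given any values.

The singular matrices have real codimension two in $\CC^{2\times2}$. By transversality, an arbitrarily $C^1$-small perturbation away from the ends achieves $\det(E_1',E_2')\ne0$. It may create a small error in $[E_1,E_2]-[E_2,E_1]$. We remove this error by a small perturbation $(\psi_1,\psi_2)$ of $E_2$, supported where \eqref{germ} holds. This is possible because the perturbation changes the difference by $-\int(\psi_2\,du_1+\psi_1\,dv_1)$, and $E_1'\ne0$.

\emph{Step 2: extension off an edge.} Take coordinates $(s,t)$ along and normal to the edge, positively oriented, and write $E_j=(u_j,v_j)$. The maps $E_j(s)+t(-v_j'(s),u_j'(s))$ agree with \eqref{germ} near the ends. On the edge they satisfy \eqref{field} with $\Gs=I$, and their Jacobian is nonzero. After a linear substitution, undone at the end, we may assume $du_1\wedge dv_1\ne0$.

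Their form $\beta$ satisfies $d\beta=O(t)$, and $d\beta=0$ near the ends. Define $\Phi$ by integrating $\beta$ first along the edge and then in the normal direction. Then $d\Phi-\beta$ is $O(t^2)$ and vanishes near the ends. Redefining $U_2$ by means of $\Phi$ changes it by $O(t^2)$. We obtain a nondegenerate pair near the edge, which equals $E_1,E_2$ on the edge and \eqref{germ} near its ends.

\emph{Step 3: assembly.} Use the same curves, up to scaling and an additive constant, on all vertical edges. Do likewise on all horizontal edges over which $\gamma$ has the same slope. The brackets on the boundary of a rectangle, or of the cap, are those of the polygon through the values at the nodes, plus the excesses of the edges with the appropriate signs.

For a rectangle of width $h$, the polygon runs along a segment and back, and contributes nothing. The two vertical edges cancel. The horizontal edges contribute $2(h/2)^2-h^2=-h^2/2$ times the excess of an edge scaled to unit length. So the boundary values are admissible. For the cap, the polygon is $\gamma$ itself, and the boundary values are admissible if the excesses are small enough.

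Up to scaling and constants there are only finitely many different boundary values. We fill each of them once by Lemma \ref{lem:collar}. This defines a conductivity in $\DD$. The Dirichlet integral of $U_j$ over each of the $1/h$ rectangles of width $h$ is $O(h^2)$, so $U_j\in H^1(\DD)$. Since $|U_j(x,h)-\gamma_j(x)|\le Ch$, the boundary value of $U_j$ is $\gamma_j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:comp}]
We use the classical formulas for coated disks and for laminates \cite{Mbook}.

\emph{Step 1: scalars.} We show that any given compact subset of the open right half-plane consists of composites, if $(\Gs_1,\Gs_2)$ is close enough to its limit. An assemblage of disks with core $s$, coating $s_0$ and core fraction $t\in[0,1]$ has the effective conductivity
\[
M(t;s,s_0)=s_0\,\frac{s+s_0+t(s-s_0)}{s+s_0-t(s-s_0)} .
\]
The arcs $M(t;\Gs_1,\Gs_2)$ and $M(t;\Gs_2,\Gs_1)$ form a closed curve of composites in the right half-plane. As $(\Gs_1,\Gs_2)\to\pm(i\rho,-i)$, they converge uniformly on the Riemann sphere to two arcs of the circle $i\RR\cup\{\infty\}$ which join the limits of $\Gs_1$ and $\Gs_2$. Since $M(\infty;s,s_0)=-s_0$, the first limiting arc avoids the limit of $-\Gs_2$, and the second avoids that of $-\Gs_1$. As $\rho\ne1$, exactly one of these two points lies on the segment between the endpoints. So the limiting arcs together go once around the circle. Close to the limit, the curve therefore winds once around each point of the compact set. The homotopy $s\mapsto M(t;s,\Gs_2)$ contracts the curve to the point $\Gs_2$ through composites. It must pass through each point of the compact set.

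\emph{Step 2: matrices.} By compactness and Step 1, it suffices to show that each $\Gs_*\in\Mcal$ has a neighborhood consisting of iterated laminates of scalars from a fixed compact subset of the right half-plane. Take $t_0>0$ with $\re\Gs_*-t_0I>0$. This matrix is a combination, with positive coefficients, of $n_k\otimes n_k$ for three pairwise independent real unit vectors $n_k$. These three matrices form a basis of the symmetric matrices. Hence
\begin{equation}\label{wires}
\Gs_*=t_0I+\sum_{k=1}^3c_k\,n_k\otimes n_k,\qquad\re c_k>0 .
\end{equation}

Laminate $C\in\Mcal$ with a fraction $t$ of the scalar $c/t$, in layers parallel to a unit vector $n$. In coordinates with first axis $n$, lamination averages the three quantities $1/\Gs_{22}$, $\Gs_{12}/\Gs_{22}$ and $\Gs_{11}-\Gs_{12}^2/\Gs_{22}$. So the laminate tends to $C+c\,n\otimes n$ as $t\to0$, locally uniformly in $(C,c)$. Apply this three times, starting from $t_0I$. We obtain continuous maps of $(c_1,c_2,c_3)$ which converge locally uniformly to the affine bijection in \eqref{wires}. By Brouwer's theorem, for a fixed small $t$ the image of a small closed ball contains a neighborhood of $\Gs_*$. The scalars used are $t_0$ and the $c_k/t$, and they lie in a compact subset of the right half-plane.
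\end{proof}

\end{document}
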